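\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tg}{\mathfrak{t}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{Thm}{Theorem}[section]
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\title[Projective representations and the Cremona group]{Most projective representations of $\mathrm{PGL}_3$ extend to the Cremona group of the plane}
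\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gizatullin asked which projective representations of $\PGL_3(\C)$ extend to birational actions of the plane Cremona group. We answer the question for all representations that do not lift to linear ones: all of them extend, except the dual plane. Those that lift extend after adding seven trivial summands, and most of them extend as they are. In particular, the action on plane curves of degree $d\geq2$ extends, with at most six exceptional values of $d$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $V=\C^3$, let $\PP^2=\PP(V)$ be the plane of lines in $V$, and let $G=\PGL(V)$. By the Noether--Castelnuovo theorem, the Cremona group $\Bir(\PP^2)$ is obtained from $G$ by adjoining one element, the involution $\sigma=[yz:xz:xy]$. It is thus natural to ask how much of the representation theory of $G$ is inherited by $\Bir(\PP^2)$, if projective transformations are replaced by birational ones.

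The following question goes back to Gizatullin \cite{Giz99}, and is recorded in \cite{Ure18,UZ19,Des21}.

\begin{quote}
Does a given homomorphism of algebraic groups $G\to\PGL_{n+1}(\C)$ extend to a group homomorphism $\Bir(\PP^2)\to\Bir(\PP^n)$?
\end{quote}

The basic example is the space of plane curves of degree $d$. A Cremona transformation does not preserve the degree of a curve, so there is no obvious candidate for an extension.

Every projective representation of $G$ has the form $\PP(W)$, where $W$ is an $\SL(V)$-module on which each central element $\zeta$ acts by the scalar $\zeta^c$, for a fixed $c\in\Z/3\Z$. We call $c$ the \emph{type} of $W$. The representation lifts to a linear representation of $G$ exactly when $c=0$. Our first result settles the question for the other two types.

\begin{ThmA}[Theorem~\ref{thm A}]
Let $W$ be a module of non-zero type, irreducible or not. The action of $G$ on $\PP(W)$ extends to $\Bir(\PP^2)$ if and only if $W\not\simeq V^*$.
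\end{ThmA}

Gizatullin constructed extensions for the spaces of conics, cubics and quartics. He showed that $\Bir(\PP^2)$ acts on triples of symmetric $d\times d$ matrices up to congruence, and for $d=2,3,4$ he identified this variety with the space of curves of degree $d$. Urech \cite{Ure18} studied the action on conics, gave further examples built from the tangent and canonical bundles, and classified the algebraic actions of $\Bir(\PP^2)$ on threefolds. The failure for the dual plane $\PP(V^*)$ is known, see \cite{Des06,Ure18}. Urech and Zimmermann \cite{UZ19} recovered Gizatullin's actions from a presentation of $\Bir(\PP^2)$. They asked whether his identification exists for all $d$, since this would give an action on the curves of each degree. To our knowledge, no extension was known for any $d\geq5$.

Write $V(a,b)\subset S^aV\otimes S^bV^*$ for the irreducible module of highest weight $(a,b)$, and $\C^m$ for the trivial module of dimension $m$. In type $0$ we prove the following.

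\begin{ThmB}[Theorem~\ref{thm B}]
Let $W$ be a module of type $0$. The action of $G$ on $\PP(W)$ extends to $\Bir(\PP^2)$, except possibly when
\[W\simeq V(a,b)\oplus\C^m,\qquad m\leq6,\quad a+b\geq4,\quad\min(a,b)<120.\]
Among these modules, at most finitely many with $\min(a,b)\geq26$ fail to extend. In particular, the action on $\PP(W\oplus\C^7)$ extends for every $W$ of type $0$.
\end{ThmB}

\begin{ThmC}[Theorem~\ref{thm C}]
The action of $G$ on the space of plane curves of degree $d\geq2$ extends to $\Bir(\PP^2)$ if $d\notin\{6,12,15,18,24,48\}$.
\end{ThmC}

In type $0$ the answer is therefore not complete: we decide neither these six degrees nor the other modules left over by Theorems B and C. We also make no claim that our actions are conjugate to Gizatullin's. When $3$ divides $d$, Theorem C uses fibrations constructed in \cite{SB88,Kat89,BBK09}, some of which were verified there by computer. Theorems A and B do not depend on them.

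The proofs start from a small supply of actions of $\Bir(\PP^2)$, obtained either geometrically or by checking defining relations. We then show that $\PP(W)$ is equivariantly birational to one of them. In non-zero type, a general point of $\PP(W)$ usually determines a point of $\PP^2$, and a Cremona transformation acts through its best projective approximation at that point. In type $0$ we use triples of points instead, together with fibrations of $\PP(W)$ by linear subspaces. This part borrows from the double bundle method of Bogomolov and Katsylo \cite{BK85}, and from the method of covariants of Shepherd-Barron \cite{SB88} and of B\"ohning and von Bothmer \cite{BB10}.

Section~\ref{sec free} collects facts on generically free actions. Sections~\ref{sec geom} and~\ref{sec rel} construct the basic actions of the Cremona group. Theorems A, B and C are proved in Sections~\ref{sec A}, \ref{sec B} and~\ref{sec C} respectively. All varieties are irreducible and defined over $\C$.

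\section{Generically free actions of $\PGL_3$}\label{sec free}

This section fixes the notation and provides the tools for comparing actions of $G$.

\begin{Def}
For $G$-varieties $X$ and $X'$, we write $X\approx X'$ if there is a $G$-equivariant birational map between them. The affine space $\A^r$ always carries the trivial action. We call $X$ \emph{generically free} if its general point has trivial stabiliser, and \emph{extendable} if the homomorphism $G\to\Bir(X)$ extends to $\Bir(\PP^2)$.
\end{Def}

If $X$ is extendable and $X'\approx X\times\A^r$, then $X'$ is extendable.

\begin{Lem}[No-name lemma, \cite{BK85}, {\cite[\S4]{CGR06}}]\label{noname}
Let $X$ be generically free and let $E$ be a $G$-linearised vector bundle of rank $r$ on $X$. Over a dense $G$-stable open subset, $E$ has a basis of invariant sections. In particular $E\approx X\times\A^r$ and $\PP(E)\approx X\times\A^{r-1}$.
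\end{Lem}

\begin{Rmk}\label{rmk sum}
Let $W_1,W_2$ be modules of the same type. The projection makes $\PP(W_1\oplus W_2)\setminus\PP(W_2)$ a $G$-linearised vector bundle over $\PP(W_1)$. If $\PP(W_1)$ is generically free, we obtain
\[\PP(W_1\oplus W_2)\approx\PP(W_1)\times\A^{\dim W_2}.\]
\end{Rmk}

The module $V(a,b)$ has type $a-b$ and dimension $\frac12(a+1)(b+1)(a+b+2)$. Put $\g=\mathfrak{sl}(V)=V(1,1)$. The irreducible modules of dimension less than $15$ are
\begin{equation}\label{small}
\begin{array}{ll}
\text{type }0:&\C,\ \g,\ S^3V,\ S^3V^*,\\
\text{type }1:&V,\ S^2V^*,\\
\text{type }2:&V^*,\ S^2V.
\end{array}
\end{equation}
The next fact is classical; we include a short proof.

\begin{Lem}\label{lem free}
If $\dim V(a,b)\geq15$, then $\PP(V(a,b))$ is generically free.
\end{Lem}

\begin{proof}
By the branching rule, $V(a,b)$ decomposes under the Levi subgroup of a root $\alpha$ into irreducible summands, whose restrictions to $\SL_2$ are the $S^{i+j}\C^2$ with $0\leq i\leq a$ and $0\leq j\leq b$. The list of the numbers $i+j$ contains either $1,1,2,2,3$ or $1,2,3,4$.

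Let $g\in G$ be a diagonal element of prime order $\ell$, and choose $\alpha$ with $\alpha(g)\neq1$. The eigenvalues of a lift of $g$ on a summand $S^k\C^2$ form a geometric progression with ratio $\alpha(g)$. So every eigenspace has codimension at least $k+1-\lceil(k+1)/\ell\rceil$ in this summand. Summing over either list, we see that the fixed locus of $g$ has codimension at least $6$ if $\ell=2$, and at least $8$ if $\ell\geq3$. The conjugacy class of $g$ has dimension $4$ in the first case and at most $6$ in the second.

If $g\neq1$ is unipotent, the closure of its class contains a transvection. Hence $g-1$ has rank at least $\sum(i+j)\geq9$ on $V(a,b)$, while the class has dimension at most $6$.

For each of these countably many classes, the points fixed by some element of the class thus lie in a proper closed subset. Every non-trivial algebraic subgroup of $G$ meets one of the classes. The set of points with trivial stabiliser is therefore dense. As it is constructible, it contains a dense open subset.
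\end{proof}

\section{Actions over one point and over three points}\label{sec geom}

The actions of this section come directly from the action of $\Bir(\PP^2)$ on the plane. We begin with the osculating projective transformation, a classical notion of projective differential geometry.

\begin{Def}
A germ $u$ of a biholomorphism of $\PP^2$ fixing $p$ is \emph{special} if, in local coordinates $z$ centred at $p$,
\[u(z)=z+O(|z|^2)\qquad\text{and}\qquad\det Du(z)=1+O(|z|^2).\]
\end{Def}

A change of coordinates $c$ multiplies the Jacobian of $u$ by $\det Dc(u(z))/\det Dc(z)$, which is $1+O(|z|^2)$. So the definition is independent of the coordinates. The special germs at $p$ form a group, and conjugation by a local isomorphism sends special germs to special germs.

\begin{Lem}\label{lem osc}
Let $f\in\Bir(\PP^2)$ be a local isomorphism at $p$. There is a unique $f_p\in G$ such that $f_p^{-1}f$ is special at $p$, and it depends regularly on $p$. Moreover, $f_p=f$ for $f\in G$, and
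\[(ff')_p=f_{f'(p)}\,f'_p\]
whenever the right hand side is defined.
\end{Lem}

\begin{proof}
The group $G$ is transitive on the tangent frames of $\PP^2$. After composing with an element of $G$, we may assume that $f(p)=p$ and $Df(p)=\mathrm{id}$. In an affine chart centred at $p$, the elements of $G$ with these two properties are the maps $z\mapsto z/(1+l(z))$, with $l$ a linear form. Their Jacobian is $(1+l)^{-3}$. Exactly one choice of $l$ makes this agree with the Jacobian of $f$ to first order. This gives existence and uniqueness, and expresses $f_p$ regularly in terms of the $2$-jet of $f$ at $p$.

Put $q=f'(p)$ and write $f=f_qu$, $f'=f'_pu'$ with $u,u'$ special. Then
\[ff'=f_qf'_p\cdot\big((f'_p)^{-1}uf'_p\big)u',\]
and the last two factors are special at $p$.
\end{proof}

\begin{Prop}\label{prop point}
If a $G$-variety $X$ admits an equivariant rational map $\pi\colon X\dashrightarrow\PP^2$, then it is extendable.
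\end{Prop}

\begin{proof}
The map $\pi$ is dominant, and its domain is $G$-stable. For $f\in\Bir(\PP^2)$ define a rational self-map of $X$ by
\[\Phi(f)(x)=f_{\pi(x)}\cdot x.\]
Then $\pi(\Phi(f)(x))=f(\pi(x))$. So these maps can be composed, and Lemma~\ref{lem osc} gives $\Phi(ff')=\Phi(f)\Phi(f')$. On $G$, the homomorphism $\Phi$ is the given action.
\end{proof}

We now pass to triples of points. Let $T\subset G$ be the diagonal torus, $\tg\subset\g$ its Lie algebra, and $N=T\rtimes S_3$ its normaliser. Let $\n$ be the $N$-module $\g/\tg$. The variety $G/T$ is the open subset $\Delta\subset(\PP^2)^3$ of non-collinear triples, on which $S_3=N/T$ acts by permuting the points. A general matrix is determined by its eigenlines and the corresponding eigenvalues, so
\begin{equation}\label{adjoint}
\g\approx(\Delta\times\tg)/S_3,\qquad\PP(\g)\approx G\times^N\PP(\tg).
\end{equation}

\begin{Def}
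We put $Y=G\times^N\big(\PP(\tg)\times\PP(\n)\big)$. It has dimension $12$.
\end{Def}

\begin{Lem}\label{lem Y}
\begin{enumerate}
\item The variety $Y$ is generically free and extendable.
\item If $X$ is generically free, then $X\times\PP(\g)\approx X\times\A^7$ and $X\times Y\approx X\times\A^{12}$.
\item If $W$ is a non-trivial module of type $0$, then $\PP(\g)\times\PP(W)$ is extendable.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The group $S_3$ acts faithfully on $\PP(\tg)$. The torus $T$ acts faithfully on $\PP(\n)$, since the weights of $\n$ are the six roots and every root is a difference of two roots. So the general point of $\PP(\tg)\times\PP(\n)$ has trivial stabiliser in $N$, and $Y$ is generically free.

The tangent bundle of $\Delta$ is $\mathcal T_\Delta=G\times^T\n$, hence $Y=(\PP(\mathcal T_\Delta)\times\PP(\tg))/S_3$. The diagonal birational action of $\Bir(\PP^2)$ on $(\PP^2)^3$ commutes with $S_3$. It lifts to $\PP(\mathcal T_\Delta)$ by differentiation. Letting it act trivially on $\PP(\tg)$, we obtain an action on $Y$.

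(2) Apply Lemma~\ref{noname} to the bundle $X\times\g\to X$. By \eqref{adjoint}, the variety $X\times Y$ is birationally the projectivisation of a $G$-linearised bundle of rank $6$ over $X\times\PP(\g)$, so the same lemma gives the second claim.

(3) The roots are weights of every non-trivial irreducible module of type $0$, and $S_3$ permutes them simply transitively. A vector of $W$ whose weight is a root $\alpha$ therefore generates the $N$-module $\mathrm{Ind}_T^N(\alpha)\simeq\n$. Write $W=\n\oplus W'$ as an $N$-module. By \eqref{adjoint},
\[\PP(\g)\times\PP(W)\approx G\times^N\big(\PP(\tg)\times\PP(\n\oplus W')\big).\]
The right hand side is birationally a $G$-linearised vector bundle over $Y$. We conclude by (1) and Lemma~\ref{noname}.
\end{proof}

\section{Actions given by generators and relations}\label{sec rel}

Some of the modules in \eqref{small} are handled by means of the following presentation.

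\begin{Prop}[\cite{UZ19}]\label{prop pres}
The group $\Bir(\PP^2)$ is generated by $G$ and $\sigma$, subject only to the relations of $G$ and to
\[\sigma^2=1,\qquad\sigma\tau=\tau\sigma\ \ (\tau\in S_3),\qquad\sigma\delta\sigma=\delta^{-1}\ \ (\delta\in T),\qquad(\sigma h)^3=1,\]
where $h=[z-x:z-y:z]$.
\end{Prop}

Both parts of the next lemma are known \cite{Des06,Giz99,Ure18}.

\begin{Lem}\label{lem known}
\begin{enumerate}
\item The dual plane $\PP(V^*)$ is not extendable.
\item The varieties $\PP(S^2V)$ and $\PP(S^2V^*)$ are extendable.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) In dual coordinates, an extension is an endomorphism $\Phi$ of $\Bir(\PP^2)$ with $\Phi(g)={}^tg^{-1}$ for $g\in G$. The map $\Phi(\sigma)\sigma$ commutes with $T$, so it belongs to $T$, because $T$ has a dense orbit. It also commutes with $S_3$, so it is trivial. Hence $\Phi(\sigma h)=\sigma\circ[-x:-y:x+y+z]$. This map sends the function $x/y$ to $y/x$, so its cube is not the identity. This contradicts $(\sigma h)^3=1$.

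(2) This is Gizatullin's theorem for conics. The two varieties are equivariantly birational by inversion of symmetric matrices.
\end{proof}

For cubics we need more than Gizatullin's theorem, namely an action on the cubic forms themselves.

\begin{Def}
A module $W$ of type $0$ is \emph{conical} if the action of $G$ on $W$ extends to a birational action of $\Bir(\PP^2)$ which commutes with scalar multiplication.
\end{Def}

Direct sums of conical modules are conical, and if $W$ is conical then $\PP(W)$ is extendable. The trivial module is conical, and so is $\g$ by \eqref{adjoint}.

We view $F\in S^3V$ as a symmetric tensor $(F_{ijk})$. Its partial derivatives correspond to the triple $\partial F=(F_1,F_2,F_3)$ of symmetric matrices $F_i=(F_{ijk})_{j,k}$. Let $\Sym_3=S^2V$ be the space of symmetric $3\times3$ matrices, on which $P\in\GL_3$ acts by the congruence $A\mapsto PA\,{}^tP$. Quotients by $\GL_3$ are taken birationally. The following lemma is classical.

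\begin{Lem}\label{lem polar}
The maps $\PP(S^3V)\dashrightarrow\Gr(3,S^2V)$ and $\PP(S^3V)\dashrightarrow(\Sym_3)^3/\GL_3$ induced by $\partial$ are birational.
\end{Lem}

\begin{proof}
For $F=xyz$, every cubic whose partial derivatives lie in the span of those of $F$ is a multiple of $F$. By semicontinuity this holds for general $F$. The first map is thus generically injective, and its source and target both have dimension $9$.

A general triple therefore has the form $A_i=\sum_lg_{il}F_l$ with $F$ general and $g\in\GL_3$. It is congruent to $\partial(gF)$, because $(gF)_i=\sum_lg_{il}\,gF_l\,{}^tg$. So the second map is dominant. Suppose that $F$ is general and that $F'_i=PF_i\,{}^tP$ for all $i$. The partial derivatives of $P^{-1}F'$ and of $F$ span the same space, so $F'=\lambda PF$ for some scalar $\lambda$. Comparing the triples gives $\lambda\sum_lP_{il}F_l=F_i$. Hence $P$ is scalar and $F'$ is proportional to $F$.
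\end{proof}

\begin{Prop}\label{prop cubics}
The modules $S^3V$ and $S^3V^*$ are conical.
\end{Prop}

\begin{proof}
Let $M$ be the quotient of $(\Sym_3)^3\times\C^*$ by $\GL_3$, where $P$ acts by congruence on the three matrices and multiplies the last coordinate $t$ by $(\det P)^6$. Let $g\in\GL(V)$ act on the triple by linear combinations, and multiply $t$ by $(\det g)^3$. A scalar $\lambda$ acts in the same way as $P=\sqrt\lambda\,I$, so we obtain an action of $G$ on $M$. Put
\[\sigma(A,B,C;t)=\Big(A^{-1},B^{-1},C^{-1};\ \frac{t}{\det(ABC)^2}\Big).\]
This map intertwines $P$ with ${}^tP^{-1}$, so it descends to $M$. On the three matrices it is Gizatullin's formula.

We check the relations of Proposition~\ref{prop pres}. The first two are immediate. For diagonal $\delta$, the map $\sigma\delta\sigma$ acts as $\delta^{-1}$ on the triple, and it multiplies $t$ by
\[\frac1{\det(ABC)^2}\cdot(\det\delta)^3\cdot\frac{\det(ABC)^2}{(\det\delta)^6}=(\det\delta)^{-3}.\]
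For the last relation we may assume $C=I$, by congruence. Since $\det h=1$,
\[\sigma h(A,B,I;t)=\Big(A',B',I;\ \frac t{\det(I-A)^2\det(I-B)^2}\Big),\]
where $A'=(I-A)^{-1}$ and $B'=(I-B)^{-1}$. We have $A''=I-A^{-1}$, $A'''=A$ and $(I-A)(I-A')(I-A'')=-I$, and likewise for $B$. So $(\sigma h)^3=1$. Thus $\Bir(\PP^2)$ acts on $M$, commuting with the scaling of $t$.

Let $I_4,I_6$ be the Aronhold invariants of ternary cubics, of degrees $4$ and $6$. Define
\[j\colon S^3V\dashrightarrow M,\qquad j(F)=(\partial F;\,I_4(F)^2).\]
This map is $\SL(V)$-equivariant, and $j(\lambda F)=(\partial F;\,\lambda^{-1}I_4(F)^2)$ in $M$. A matrix $P$ fixing a general triple satisfies $(\det P)^2=1$, so the general fibre of $M\dashrightarrow(\Sym_3)^3/\GL_3$ is $\C^*$, with coordinate $t$. By Lemma~\ref{lem polar}, $j$ is birational. Hence $S^3V$ is conical.

Lemma~\ref{lem polar} and passage to annihilators give
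\[\PP(S^3V)\approx\Gr(3,S^2V)\approx\Gr(3,S^2V^*)\approx\PP(S^3V^*).\]
Represent this map by $\Psi\colon S^3V\to S^3V^*$, with coprime homogeneous components of degree $e$. It is equivariant, because $\SL(V)$ has no non-trivial character. We claim that $e$ is odd. Put a general $F$ in Hesse form, so that it is fixed by a transposition $\tau$ of the coordinates. Equivariance under $-\tau\in\SL(V)$ gives $\tau\Psi(F)=(-1)^{e+1}\Psi(F)$. If $e$ were even, $\Psi(F)$ would be antisymmetric in two variables, hence reducible. This contradicts dominance.

The map $(I_4/I_6)^{(e-1)/2}\Psi$ is therefore an equivariant birational map $S^3V\dashrightarrow S^3V^*$, homogeneous of degree $1$. So $S^3V^*$ is conical too.
\end{proof}

\begin{Cor}\label{cor small}
If $W$ has type $0$ and all its irreducible summands have dimension less than $15$, then $\PP(W)$ is extendable.
\end{Cor}

\begin{proof}
By \eqref{small}, $W$ is a sum of conical modules.
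\end{proof}

\section{The dual plane is the only exception of non-zero type}\label{sec A}

\begin{Thm}[Theorem A]\label{thm A}
Let $W$ be a module of non-zero type. Then $\PP(W)$ is extendable if and only if $W\not\simeq V^*$.
\end{Thm}

\begin{proof}
We first show that there is an equivariant rational map $\PP(W_1)\dashrightarrow\PP^2$ for each of the following modules $W_1$ of non-zero type:
\begin{enumerate}
\item $V$, $V^*\oplus V^*$ and $V^*\oplus S^2V$;
\item the irreducible modules of dimension at least $15$;
\item $(S^2V)^{\oplus3}$ and $(S^2V^*)^{\oplus3}$.
\end{enumerate}
In (1) we take respectively the identity, the intersection point of two lines, and the contraction $V^*\times S^2V\to V$.

In (2) and (3) the variety $\PP(W_1)$ is generically free. For (2) this is Lemma~\ref{lem free}. For (3), the stabiliser of two general conics permutes their four common points. It is therefore finite, and none of its non-trivial elements preserves a general third conic. Now the centre of $\SL(V)$ acts trivially on one of the bundles $V\otimes\mathcal O(\pm1)$ over $\PP(W_1)$, because the type is non-zero. By Lemma~\ref{noname} this bundle has a non-zero invariant rational section, and the section defines the required map.

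If $W$ has such a summand $W_1$, we compose with the projection $\PP(W)\dashrightarrow\PP(W_1)$ and apply Proposition~\ref{prop point}. Otherwise, by \eqref{small}, $W$ is one of
\[V^*,\qquad S^2V,\qquad S^2V^*,\qquad(S^2V)^{\oplus2},\qquad(S^2V^*)^{\oplus2}.\]
The first three are covered by Lemma~\ref{lem known}. The projectivisations of the last two are equivariantly birational, via $(q_1,q_2)\mapsto(q_1^{-1},q_2^{-1})$.

It remains to treat $W=(S^2V^*)^{\oplus2}$. A general point of $\PP(W)$ is a pencil of conics with a parametrisation by $\PP^1$. The pencil is determined by its four base-points. The parametrisation is determined by the parameters of the three singular members, which correspond to the three ways of dividing the base-points into two pairs. Hence
\[\PP(W)\approx\big((\PP^2)^4\times(\PP^1)^3\big)/S_4,\]
where $S_4$ permutes the factors $\PP^1$ through its quotient $S_3$, and $G$ acts trivially on them. The diagonal action of $\Bir(\PP^2)$ on $(\PP^2)^4$ commutes with $S_4$, so it descends to the quotient.
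\end{proof}

\section{Most representations of type zero extend}\label{sec B}

The main tool of this section is Proposition~\ref{prop linear}, which compares $\PP(W)$ with the variety $Y$ of Section~\ref{sec geom}. It is a variant of the double bundle method in which the base of the fibration need not be known.

\begin{Prop}\label{prop linear}
Let $W$ be a module of type $0$, let $B$ be a generically free $G$-variety, and let $\pi\colon\PP(W)\dashrightarrow B$ be a dominant equivariant map. Suppose that the general fibre of $\pi$ is an open subset of a linear subspace of dimension $r\geq12$. Then $\PP(W)$ is extendable.
\end{Prop}

\begin{proof}
The linear spans of the fibres form a $G$-linearised vector bundle $E$ over an open subset of $B$, and $\PP(W)\approx\PP(E)$. Lemmas~\ref{noname} and~\ref{lem Y}(2) give
\begin{equation}\label{first}
\PP(W)\approx B\times\A^r\approx Y\times B\times\A^{r-12}.
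\end{equation}

Put $s=\dim B$, so that $\dim\PP(W)=r+s$. By Lemma~\ref{noname}, there are equivariant maps $e_0,\dots,e_{r+s}$ from an open subset of $Y$ to $W$ which form a basis at every point. Let $L_y\subset\PP(W)$ be the $s$-plane spanned by $e_0(y),\dots,e_s(y)$.

Consider the following condition on a pair $(y,b)$: the plane $L_y$ meets $\PP(E_b)$ in exactly one point, and this point lies in $\pi^{-1}(b)$. The condition is open. After a constant linear change of the $e_i$, we may assume that it holds for one pair, and then it holds for the general pair. Consequently
\[Y\times\PP^s\dashrightarrow Y\times B,\qquad(y,[c_0:\dots:c_s])\longmapsto\Big(y,\ \pi\big(\big[\textstyle\sum c_ie_i(y)\big]\big)\Big)\]
is birational. It is equivariant for the trivial action on $\PP^s$. Together with \eqref{first}, this gives $\PP(W)\approx Y\times\A^{r+s-12}$, which is extendable.
\end{proof}

We construct such fibrations from a quadratic covariant. Let $u_1,u_2,u_3$ be the standard basis of $V$, and $x_1,x_2,x_3$ the dual basis. The ring
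\[R=\C[u,x]/(u_1x_1+u_2x_2+u_3x_3)\]
is a unique factorisation domain, and its part of degree $a$ in $u$ and $b$ in $x$ is $V(a,b)$. For fixed $x\neq0$, an element of $V(a,b)$ restricts to a binary form of degree $a$ on the plane $x^\perp=\{u\mid\sum u_ix_i=0\}$.

Fix $W=V(a,b)$ of type $0$ with $4\leq a\leq b$, and write $a=2k+\varepsilon$ with $\varepsilon\in\{0,1\}$. Let $u'$ be a second set of variables. The operator $\Omega=\det(x,\partial_u,\partial_{u'})$ commutes with multiplication by $\sum u_ix_i$ and by $\sum u'_ix_i$. Hence
\[\langle w,w'\rangle=\Omega^{2k}\big(w(u,x)\,w'(u',x)\big)\big|_{u'=u}\]
defines a symmetric equivariant bilinear map
\[W\times W\longrightarrow U:=V(2\varepsilon,2b+2k).\]
On each plane $x^\perp$ it is the transvectant of order $2k$ of binary forms. We put $\kappa(w)=\langle w,w\rangle$.

\begin{Lem}\label{lem isotropic}
Let $0\neq\xi\in\g=V(1,1)$ and put $m=k+\varepsilon+1$. The subspace
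\[\Lambda_\xi=\xi^m\cdot V(a-m,b-m)\subset W\]
satisfies $\langle\Lambda_\xi,\Lambda_\xi\rangle=0$.
\end{Lem}

\begin{proof}
For general $x$, choose coordinates $(s,t)$ on $x^\perp$ with $s=\xi$. There $\Omega$ is a multiple of $\partial_s\partial_{t'}-\partial_t\partial_{s'}$, so each term of $\Omega^{2k}$ involves $2k$ derivatives in $s$ and $s'$ altogether. For $w,w'\in\Lambda_\xi$, the restriction of $\langle w,w'\rangle$ is therefore divisible by $s^{2m-2k}=s^{2\varepsilon+2}$. It is a binary form of degree $2\varepsilon$, so it vanishes.
\end{proof}

\begin{Lem}\label{lem image}
The map $\kappa$ is not zero, and the closure $Z\subset\PP(U)$ of its projectivised image is generically free.
\end{Lem}

\begin{proof}
The group $G$ acts properly on the open set of stable points of $\PP(U)$ \cite[Corollary~2.5]{MFK}. The stabilisers thus form a finite group scheme over this set, and the stable points with trivial stabiliser form an open subset. It suffices to find one such point in $Z$.

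Let $f(x)$ be a general form of degree $b$, and let $w=f\cdot(u_1^a+u_2^a+u_3^a)$. Since $\Omega$ does not differentiate in $x$, the element $\kappa(w)$ is a non-zero multiple of $f^2v$, where
\[v=(u_2u_3)^\varepsilon x_1^{2k}+(u_1u_3)^\varepsilon x_2^{2k}+(u_1u_2)^\varepsilon x_3^{2k}.\]
Evaluating at $u=(1,1,0)$, $x=(0,0,1)$ shows that $v\neq0$ in $R$.

The line $\C v$ is preserved by the permutation matrices and by the diagonal matrices whose entries are $a$-th roots of unity. Together these act irreducibly on $V$. By Kempf's theorem \cite{Kem78}, the stabiliser of an unstable line lies in a proper parabolic subgroup. Hence $v$ is semistable. The form $f$ is stable, as it defines a smooth curve of degree at least $3$ \cite[Proposition~4.2]{MFK}.

For a non-trivial one-parameter subgroup of $\SL(V)$, let $\mu(\cdot)$ be the largest weight occurring in a non-zero element of $R$. As $R$ is a domain,
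\[\mu(f^2v)=2\mu(f)+\mu(v)>0.\]
By the Hilbert--Mumford criterion, $f^2v$ is stable.

Suppose that $g\in\SL(V)$ preserves the line $\C f^2v$. Then $(gf)^2$ divides $f^2v$. The elements $f$ and $gf$ are prime in $R$, and $v$ has degree $2k<2b$ in $x$. So $gf$ is proportional to $f$. By Lemma~\ref{lem free}, $g$ is trivial in $G$.
\end{proof}

\begin{Prop}\label{prop regular}
Let $V(a,b)$ have type $0$. Then $\PP(V(a,b))$ is extendable if $\min(a,b)\geq120$, and also for all but finitely many $(a,b)$ with $\min(a,b)\geq26$.
\end{Prop}

\begin{proof}
We verify the hypotheses of Proposition~\ref{prop linear} for $W=V(a,b)$. They are preserved when all actions are twisted by $g\mapsto{}^tg^{-1}$, so we may assume $a\leq b$.

By Lemmas~\ref{lem image} and~\ref{noname}, there is an equivariant rational map $\xi\colon Z\dashrightarrow\g\setminus\{0\}$. For general $w\in W$ put
\[\Lambda(w)=\Lambda_{\xi([\kappa(w)])},\qquad K(w)=\{\lambda\in\Lambda(w)\mid\langle w,\lambda\rangle=0\}.\]
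Note that $w\notin K(w)$, since $\kappa(w)\neq0$. Let $w'=cw+\lambda$ with $c\neq0$ and $\lambda\in K(w)$. Lemma~\ref{lem isotropic} gives $\kappa(w')=c^2\kappa(w)$, so $\Lambda(w')=\Lambda(w)$. It also gives $\langle w',\cdot\rangle=c\langle w,\cdot\rangle$ on $\Lambda(w)$, so $K(w')=K(w)$.

Therefore
\[\pi\colon[w]\longmapsto\C w\oplus K(w)\]
is an equivariant rational map from $\PP(W)$ to a Grassmannian, and its fibre through a general point $[w]$ is an open subset of $\PP(\C w\oplus K(w))$. Let $B$ be the closure of the image of $\pi$. The map $[w]\mapsto[\kappa(w)]$ is constant on the fibres, so it factors through a dominant equivariant map $B\dashrightarrow Z$. Hence $B$ is generically free.

The fibres of $\pi$ have dimension $\dim K(w)\geq\dim\Lambda(w)-\dim U$. Put $\beta=b-\varepsilon$, so that $\beta\geq2k$. The dimension formula gives
\begin{align*}
\dim\Lambda(w)&=\tfrac12k\beta(\beta-k),\\
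\dim U&\leq3(2\beta+2k+3)(\beta+k+3)\leq6(\beta+k+3)^2-12.
\end{align*}
So Proposition~\ref{prop linear} applies as soon as
\begin{equation}\label{ineq}
k\beta(\beta-k)\geq12(\beta+k+3)^2.
\end{equation}
If $a\geq120$, then $k\geq60$ and $\beta\geq120$. The left hand side of \eqref{ineq} is then at least $30\beta^2$, and the right hand side is at most $12(\frac{61}{40}\beta)^2<28\beta^2$. For each $a$ with $26\leq a<120$ we have $k\geq13$, so \eqref{ineq} holds for all large $b$.
\end{proof}

\begin{Thm}[Theorem B]\label{thm B}
Let $W$ be a module of type $0$ such that $\PP(W)$ is not extendable. Then $W\simeq V(a,b)\oplus\C^m$ with $m\leq6$, $a+b\geq4$ and $\min(a,b)<120$. At most finitely many such $W$ have $\min(a,b)\geq26$.
\end{Thm}

\begin{proof}
By Corollary~\ref{cor small}, we can write $W=W_1\oplus W_2$, where $W_1=V(a,b)$ has dimension at least $15$. In type $0$ this means $a+b\geq4$. Put $m=\dim W_2$. Lemma~\ref{lem free} and Remark~\ref{rmk sum} give $\PP(W)\approx\PP(W_1)\times\A^m$. If $m\geq7$, then
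\[\PP(W)\approx\PP(W_1)\times\PP(\g)\times\A^{m-7}\]
by Lemma~\ref{lem Y}(2), and this is extendable by Lemma~\ref{lem Y}(3). So $m\leq6$, and $W_2$ is trivial by \eqref{small}. Finally, $\PP(W_1)$ is not extendable, and Proposition~\ref{prop regular} gives the remaining claims.
\end{proof}

\section{The Cremona group acts on plane curves of a given degree}\label{sec C}

The space of plane curves of degree $d$ is $\PP(V(0,d))$. Its fibrations by linear subspaces have been studied in order to prove the rationality of moduli spaces of plane curves. They are obtained by sending a form to the kernel of a matrix which depends linearly on it. We use the following outcome of these constructions.

\begin{Prop}[\cite{SB88,Kat89,BBK09}]\label{prop cited}
Let $d\geq9$ be a multiple of $3$ different from $12,15,18,24,48$.
\begin{enumerate}
\item If $d\neq27$, there is a dominant equivariant map $\PP(V(0,d))\dashrightarrow\PP(U_d)$ to a generically free projective representation, whose general fibre is open in a linear subspace of dimension at least $12$.
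\item $\PP(V(0,27))\approx\PP\big(V(11,2)\oplus V(15,0)\big)$.
\end{enumerate}
\end{Prop}

For $d\equiv1\pmod4$ the map is Shepherd-Barron's \cite{SB88}; it is given by the kernel of an alternating form. For $d\geq210$ it is Katsylo's double bundle \cite{Kat89}. The other degrees, including $27$, are treated in \cite[\S4]{BBK09}, where the ranks of the matrices are checked by computer.

\begin{Thm}[Theorem C]\label{thm C}
If $d\geq2$ and $d\notin\{6,12,15,18,24,48\}$, then $\PP(V(0,d))$ is extendable.
\end{Thm}

\begin{proof}
If $3$ does not divide $d$, this is Theorem~\ref{thm A}. The case $d=3$ is Gizatullin's, and is contained in Corollary~\ref{cor small}. For $d=27$, combine Proposition~\ref{prop cited}(2) with Theorem~\ref{thm B}. For the other degrees, combine Proposition~\ref{prop cited}(1) with Proposition~\ref{prop linear}.
\end{proof}

\begin{thebibliography}{BBK09}

\bibitem[BK85]{BK85} F.~A.~Bogomolov, P.~I.~Katsylo, \emph{Rationality of some quotient varieties}, Mat. Sb. 126 (1985), 584--589.

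\bibitem[BB10]{BB10} C.~B\"ohning, H.-C.~Graf von Bothmer, \emph{Rationality of the moduli spaces of plane curves of sufficiently large degree}, Invent. Math. 179 (2010), 159--173.

\bibitem[BBK09]{BBK09} C.~B\"ohning, H.-C.~Graf von Bothmer, J.~Kr\"oker, \emph{Rationality of moduli spaces of plane curves of small degree}, Experiment. Math. 18 (2009), 499--508.

\bibitem[CGR06]{CGR06} V.~Chernousov, P.~Gille, Z.~Reichstein, \emph{Resolving $G$-torsors by abelian base extensions}, J. Algebra 296 (2006), 561--581.

\bibitem[D\'es06]{Des06} J.~D\'eserti, \emph{Sur les automorphismes du groupe de Cremona}, Compos. Math. 142 (2006), 1459--1478.

\bibitem[D\'es21]{Des21} J.~D\'eserti, \emph{The Cremona group and its subgroups}, Math. Surveys Monogr. 252, Amer. Math. Soc., 2021.

\bibitem[Giz99]{Giz99} M.~Gizatullin, \emph{On some tensor representations of the Cremona group of the projective plane}, in: New trends in algebraic geometry (Warwick, 1996), London Math. Soc. Lecture Note Ser. 264, 1999, 111--150.

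\bibitem[Kat89]{Kat89} P.~I.~Katsylo, \emph{Rationality of moduli varieties of plane curves of degree $3k$}, Math. USSR-Sb. 64 (1989), 375--381.

\bibitem[Kem78]{Kem78} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978), 299--316.

\bibitem[MFK94]{MFK} D.~Mumford, J.~Fogarty, F.~Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

\bibitem[SB88]{SB88} N.~I.~Shepherd-Barron, \emph{The rationality of some moduli spaces of plane curves}, Compositio Math. 67 (1988), 51--88.

\bibitem[Ure18]{Ure18} C.~Urech, \emph{On homomorphisms between Cremona groups}, Ann. Inst. Fourier 68 (2018), 53--100.

\bibitem[UZ19]{UZ19} C.~Urech, S.~Zimmermann, \emph{A new presentation of the plane Cremona group}, Proc. Amer. Math. Soc. 147 (2019), 2741--2755.

\end{thebibliography}

\end{document}
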